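\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hm}{\mathcal H}

\begin{document}

\title{On partial regularity for Monge-Amp\`ere type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the interior regularity of viscosity solutions of Monge-Amp\`ere type equations under the weak Ma--Trudinger--Wang condition alone. No generating function, barrier, monotonicity or boundary condition is assumed. Solutions belong to $W^{2,1}_{\rm loc}$ and are smooth outside a closed set of locally finite Hausdorff measure for the gauge $r^{n-1}\log(1/r)$. The power of the logarithm is optimal in every dimension $n\ge3$. In two dimensions we prove a purely interior second derivative estimate, and show that the condition is necessary and sufficient for all solutions to be smooth.
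\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with weak solutions of the Monge-Amp\`ere type equation
\begin{equation}\label{eq}
\det[D^2u-A(x,u,Du)]=B(x,u,Du)\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is a domain and $n\ge2$. The symmetric matrix $A$ and the function $B>0$ are smooth in $(x,z,p)\in\Omega\times\R\times\R^n$. We write $Mu=D^2u-A(\cdot,u,Du)$ and call a $C^2$ solution \emph{elliptic} if $Mu>0$. Indices after a comma denote derivatives in $p$. The matrix $A$ is \emph{regular} if
\begin{equation}\label{reg}
A_{ij,kl}\,\xi_i\xi_j\eta_k\eta_l\ge0\qquad\text{whenever }\xi\perp\eta,
\end{equation}
and \emph{strictly regular} if the inequality is strict for $\xi,\eta\neq0$. These conditions come from \cite{MTW,TW}.

For regular $A$, Jiang, Trudinger and Xiang \cite{JTX} solved the Neumann problem for \eqref{eq} classically, extending the theorem of Lions, Trudinger and Urbas \cite{LTU}. They assume that $A$ and $B$ are monotone in $z$ and that an elliptic supersolution satisfies the boundary condition. As they point out, for general oblique conditions Pogorelov's example rules out classical solutions even when $A=0$. One is therefore led to ask how much regularity follows from \eqref{reg} by itself. We answer this question in the interior of $\Omega$.

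A locally Lipschitz function $u$ is a \emph{subsolution} if $M\psi\ge0$ and $\det M\psi\ge B(\cdot,\psi,D\psi)$ at every point where a function $\psi\in C^2$ touches $u$ from above. It is a \emph{supersolution} if $\det M\psi\le B(\cdot,\psi,D\psi)$ at every point where $\psi$ touches $u$ from below and $M\psi>0$. A \emph{viscosity solution} is both. Its \emph{singular set} $\Sigma$ is the relatively closed set of points near which it is not $C^\infty$. We denote by $\Hm_\gamma$ the Hausdorff measure with gauge $r^{n-1}(\log\frac1r)^\gamma$, and we set
\begin{equation}\label{R}
\delta_j=\partial_{x_j}+p_j\partial_z+A_{jm}\partial_{p_m},\qquad R_{kjl}=\delta_jA_{kl}-\delta_lA_{kj}.
\end{equation}

\begin{Theorem}\label{T1}
Let $A$ be regular and let $u$ be a viscosity solution of \eqref{eq}. Then $u\in W^{2,1}_{\rm loc}(\Omega)$, and for $\Omega'\Subset\Omega''\Subset\Omega$ and $K\ge2$,
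\begin{equation}\label{main}
\Hm_1(\Sigma\cap\Omega')\le C,\qquad \int_{\Omega'\cap\{|D^2u|>K\}}|D^2u|\le\frac{C}{\log K},
\end{equation}
where $C$ depends on $n,A,B,\Omega',\Omega''$ and $\|u\|_{C^{0,1}(\Omega'')}$. If $R\equiv0$, the same holds with $\Hm_2$ and $(\log K)^2$ in place of $\Hm_1$ and $\log K$.
\end{Theorem}

In particular $\Sigma$ has zero $(n-1)$-dimensional measure, and $D^2u$ lies locally in $L\log^\gamma L$ for all $\gamma<1$. Since the theorem is local, it applies to viscosity solutions of the Neumann, oblique and Dirichlet problems alike.

The tensor $R$ is the obstruction to integrating the system $D^2u=A(\cdot,u,Du)$, because $[\delta_j,\delta_l]=R_{kjl}\partial_{p_k}$. It vanishes for the prescribed Jacobian equations of optimal transportation and geometric optics. Indeed, there $A=-Y_p^{-1}(Y_x+Y_z\otimes p)$ for a mapping $Y$ with $\det Y_p\ne0$, so that $\delta_jY=0$ for all $j$. Our next result shows that this obstruction really enlarges the singular set, and that the power of the logarithm in \eqref{main} cannot be increased.

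\begin{Theorem}\label{T2}
Let $n\ge3$, $\gamma>1$, $B=1$ and $A=-x_1p_1\,e_3\otimes e_3$, which is regular. There are a viscosity solution $u$ of \eqref{eq} in a cube $\Omega$ and a set $\Omega'\Subset\Omega$ such that $\Hm_\gamma(\Sigma\cap\Omega')>0$ and, for some $c>0$ and all large $K$,
\[
\int_{\Omega'\cap\{|D^2u|>K\}}|D^2u|\ge c(\log K)^{-\gamma}.
\]
\end{Theorem}

In the plane there are no singularities, and this property characterises \eqref{reg}.

\begin{Theorem}\label{T3}
Let $n=2$.
\begin{itemize}
\item[(i)] If $A$ is regular, every viscosity solution of \eqref{eq} is smooth, and $\sup_{\Omega'}|D^2u|\le C$ with $C$ as in Theorem \ref{T1}.
\item[(ii)] If $A$ is not regular, then for some smooth $B>0$ there is a viscosity solution in a subdomain of $\Omega$ whose singular set is a curve.
\end{itemize}
\end{Theorem}

The closest earlier results are those of Mooney \cite{M1,M2} for $A=0$. For right hand sides that are merely bounded between positive constants, he proved that the set where strict convexity fails has zero $(n-1)$-dimensional measure, and that $D^2u\in L\log^\epsilon L$ for some $\epsilon>0$. He also showed that a large power of the logarithm is impossible. We require smooth $B$, but allow every regular $A$. For $n=2$ and $A=0$ the interior estimate is due to Heinz \cite{H}; see \cite{CHO,Liu} for recent proofs and \cite{S} for lower order terms of special structure. Part (ii) of Theorem \ref{T3} is modelled on the Heinz--Lewy example \cite{S}. Its counterpart in optimal transportation is due to Loeper \cite{Lo}.

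For strictly regular $A$, interior estimates were found in \cite{MTW}. Under \eqref{reg}, the Pogorelov estimates of \cite{LT} need a comparison function lying above the solution and agreeing with it on the boundary. The local theories of \cite{FL,FKM,GK} rest on the supports supplied by a cost or generating function. Such supports, and the sections used by Mooney, are not available when $R\ne0$.

We work instead with the logarithm $b$ of the largest eigenvalue of $Mu$. The computation of Trudinger and Wang \cite{TW} yields a Jacobi inequality for $b$, of the kind used in integral arguments by Warren and Yuan \cite{WY}; see also \cite{Y,CZ} for $A=0$. The linearised operator differs from an operator in divergence form by a drift, proportional to $R$, which cannot be absorbed by the Cauchy inequality. The main observation is that this drift has a null Lagrangian structure, so that its divergence is integrable. This leads to a weighted energy estimate for $b$, which we then restrict to lines.

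Section \ref{S2} contains these a priori estimates. In Section \ref{S3} we localise the set where second derivatives can be large, and approximate viscosity solutions by means of the oblique boundary estimates of \cite{JTX}. This proves Theorems \ref{T1} and \ref{T3}(i). The examples are constructed in Section \ref{S4}. Regularity at the boundary is not treated here.

\section{Second derivative estimates}\label{S2}

Let $Q_s=(-s,s)^n$. In this section $A$ is regular and $u$ is a smooth elliptic solution of \eqref{eq} in $Q_{4d}\Subset\Omega$, with $|u|,|Du|\le M_0$. Put $\tilde B=\log B$. The constants $c$, $C$ and those in $O(\cdot)$ depend only on $n,d,M_0$ and the $C^2$ norms of $A$ and $\tilde B$ on $\overline Q_{4d}\times\{|z|,|p|\le M_0\}$. We let $\omega\le C$ be the $C^1$ norm of $R$ on the same set.

Write $w=Mu$, let $(w^{ij})$ be its inverse and $\lambda$ its largest eigenvalue, and set
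\[
b=\log\lambda,\qquad \T=\textstyle\sum_i w^{ii},\qquad \D=\det(I+w),
\]
\[
L=w^{ij}(D_{ij}-A_{ij,k}D_k)-\tilde B_{p_k}D_k,\qquad |\xi|_w^2=w^{ij}\xi_i\xi_j.
\]
The equation gives $\lambda,\T\ge c$ and $\lambda+\T\le C\D$. Moreover $|D^2u|\le C\lambda$, and every minor of $D^2u$ is bounded by $C\D$. The function $u+C|x|^2$ is convex, has bounded gradient, and has Hessian at least $I+w$. Hence
\begin{equation}\label{mass}
\int_{Q_{4d}}\D\le C,\qquad \int_{\ell} w_{ii}\le C
\end{equation}
for every segment $\ell\subset Q_{4d}$ parallel to $e_i$.

\begin{Lemma}\label{L21}
Let $\xi$ be a unit eigenvector of $w(x_0)$ for $\lambda(x_0)$, and let $\beta=\log(w_{ij}\xi_i\xi_j)$. Then, with $c_n=1/(2n)$,
\begin{equation}\label{jac}
L\beta\ge c_n|D\beta|_w^2-C(\lambda+\T)\quad\text{at }x_0.
\end{equation}
\end{Lemma}

\begin{proof}
Rotate so that $w(x_0)$ is diagonal and $\xi=e_1$. Differentiation of $\log\det w=\tilde B$ gives
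\begin{equation}\label{diff}
w^{ij}D_kw_{ij}=D_k\tilde B=O(\lambda),\qquad
w^{ij}D_{11}w_{ij}=\sum_{i,j}w^{ii}w^{jj}(D_1w_{ij})^2+D_{11}\tilde B.
\end{equation}
We have $D_kA_{ij}=O(\lambda)$, $u_{k1}=\lambda\delta_{k1}+O(1)$ and $u_{k11}=D_kw_{11}+O(\lambda)$. Therefore
\[
D_{11}\tilde B=\tilde B_{p_k}D_kw_{11}+O(\lambda^2),\qquad
D_{11}A_{ij}=A_{ij,k}D_kw_{11}+\lambda^2A_{ij,11}+O(\lambda).
\]
Also $w^{ij}u_{ijk}=O(\lambda\T)$ by \eqref{diff}, and $w^{ij}u_{ki}u_{lj}=O(\lambda+\T)$. Thus $w^{ij}D_{ij}A_{11}=O(\lambda\T)$. By \eqref{reg}, $A_{ii,11}\ge0$ for $i>1$, so that $w^{ij}A_{ij,11}\ge-C/\lambda$. Inserting these relations into the identity $D_{ij}w_{11}=D_{11}w_{ij}+D_{11}A_{ij}-D_{ij}A_{11}$, we obtain
\[
L\beta\ge\frac1\lambda\sum_{i,j}w^{ii}w^{jj}(D_1w_{ij})^2-\sum_iw^{ii}\beta_i^2-C(\lambda+\T).
\]
In the first sum, including the factor $1/\lambda$, the term $i=j=1$ equals $w^{11}\beta_1^2$. Since $D_1w_{1i}=\lambda(\beta_i+O(1))$, the terms with exactly one index equal to $1$ contribute at least $\frac32\sum_{i>1}w^{ii}\beta_i^2-C\T$. By \eqref{diff}, the terms with $i=j>1$ contribute at least
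\[
\frac{(D_1\tilde B-\beta_1)^2}{(n-1)\lambda}\ge\frac{w^{11}\beta_1^2}{2(n-1)}-C\lambda .
\]
This proves \eqref{jac}.
\end{proof}

The function $b$ is the supremum of the functions $\log(w_{ij}\xi_i\xi_j)$ over $|\xi|=1$, so it is locally semiconvex. At a point of twice differentiability we have $Db=D\beta$ and $D^2b\ge D^2\beta$, and the singular part of $D^2b$ is non-negative. Hence \eqref{jac} holds for $b$ in the sense of measures.

We now pass to divergence form. Let $W^{ij}=Bw^{ij}$ be the cofactors of $w$, and put $\E=W^{ij}b_ib_j$.

\begin{Lemma}\label{L22}
There is a smooth vector field $V$ with $|V|+|\operatorname{div}V|\le C\omega\D$ such that, in the sense of measures,
\begin{equation}\label{div}
D_j(W^{ij}b_i)+V\cdot Db\ge\frac{c_n}2\E-C\D.
\end{equation}
\end{Lemma}

\begin{proof}
The second derivatives of the determinant,
\[
W^{ij,kl}=B(w^{ij}w^{kl}-w^{il}w^{jk}),
\]
are antisymmetric in $j,l$. (Here the comma does not indicate a $p$ derivative.) Third derivatives of $u$ therefore drop out of $D_jW^{ij}=W^{ij,kl}D_jw_{kl}$. Using $D_jA_{kl}=\delta_jA_{kl}+A_{kl,m}w_{mj}$, we find
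\begin{equation}\label{cof}
D_jW^{ij}=-W^{kl}A_{kl,i}+W^{il}A_{kl,k}-V^i,\qquad V^i=\sum_{k}\sum_{j<l}W^{ij,kl}R_{kjl}.
\end{equation}
Consequently the left hand side of \eqref{div} equals
\[
B\,Lb+B\tilde B_{p_k}b_k+W^{il}A_{kl,k}b_i.
\]
The last two terms are bounded by $C\sqrt{(\lambda+\T)\E}$, and \eqref{div} follows from \eqref{jac}.

It remains to estimate $V$. For any function $f$, the quantity $W^{ij,kl}f_i$ with $j\ne l$ is the determinant of the matrix obtained from $w$ on replacing row $j$ by $Df$ and row $l$ by $e_k$. Hence $(V\cdot Df)\,dx=df\wedge\Theta$, where $\Theta$ is the pullback under $x\mapsto(x,u,Du)$ of an $(n-1)$-form
\[
\theta=\sum_k\sum_{j<l}\pm R_{kjl}\,dx_k\wedge\bigwedge_{m\ne j,l}(dp_m-A_{mq}\,dx_q).
\]
Then $(\operatorname{div}V)\,dx=d\Theta$ is the pullback of $d\theta$. The coefficients of $\theta$ and $d\theta$ are bounded by $C\omega$. The coefficients of the pullback of a product of the forms $dx_i$, $dz$, $dp_i$ are combinations of minors of $D^2u$ with bounded coefficients, and so they are bounded by $C\D$.
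\end{proof}

\begin{Lemma}\label{L23}
For $J\ge1$ we have $\displaystyle\int_{Q_{3d}\cap\{b<J\}}\E\le C(1+\omega J)$.
\end{Lemma}

\begin{proof}
Let $\eta\in C_0^\infty(Q_{4d})$ equal $1$ on $Q_{3d}$, and define
\[
\zeta(t)=\min\{1,e^{-c_n(t-J)/4}\},\qquad Z(t)=\int_0^t\zeta.
\]
Since $b\ge-C$, we have $|Z(b)|\le CJ$. Multiply \eqref{div} by $\eta^2\zeta(b)$ and integrate by parts. The cutoff term satisfies
\[
2|\eta\zeta W^{ij}b_i\eta_j|\le\frac{c_n}4\eta^2\zeta\E+C\D.
\]
For the drift term, Lemma \ref{L22} and \eqref{mass} give
\[
\int\eta^2\zeta(b)\,V\cdot Db=-\int Z(b)\operatorname{div}(\eta^2V)\le C\omega J.
\]
Thus $\int\eta^2(\zeta'+\frac{c_n}4\zeta)(b)\,\E\le C(1+\omega J)$. The factor $\zeta'+\frac{c_n}4\zeta$ equals $c_n/4$ below $J$ and vanishes above $J$.
\end{proof}

For the level sets of $b$ we use the notation
\[
E_J=Q_{3d}\cap\{b>J\},\qquad \tau(J)=\frac\omega J+\frac1{J^2}.
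\]

\begin{Lemma}\label{L24}
Let $J\ge1$.
\begin{itemize}
\item[(i)] The projection of $E_J$ along any $e_i$ has $(n-1)$-dimensional measure at most $C\tau(J)$.
\item[(ii)] $\int_{E_J}\lambda\le C\tau(J)$.
\item[(iii)] For some $t\in(J,2J)$, the perimeter of $E_t$ in $Q_{3d}$ is at most $C\tau(J)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Consider the chords $\ell$ of $Q_{3d}$ that are parallel to $e_i$ and meet $E_J$. By \eqref{mass}, those on which $b>J/2$ everywhere have total projected measure at most $Ce^{-J/2}$. On each of the others, $b$ passes from $J/2$ to $J$. Since $b_i^2\le w_{ii}|Db|_w^2$, the Cauchy inequality and \eqref{mass} give, for almost every such chord,
\[
\frac{J^2}4\le\Big(\int_{\ell\cap\{b<J\}}|b_i|\Big)^2\le C\int_{\ell\cap\{b<J\}}\E .
\]
Integrating over the chords and applying Lemma \ref{L23} proves (i). From (i) and \eqref{mass} we get $\int_{E_J}w_{ii}\le C\tau(J)$ for each $i$, which is (ii). Finally $|Db|^2\le C\lambda\E$, so
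\[
\int_{E_J\cap\{b<2J\}}|Db|\le C\,\tau(J)^{1/2}(1+\omega J)^{1/2}=CJ\tau(J),
\]
and (iii) follows from the coarea formula.
\end{proof}

\begin{Lemma}\label{L25}
If $n=2$, then $|D^2u|\le C$ in $Q_d$.
\end{Lemma}

\begin{proof}
In the plane $\T=\operatorname{tr}w/B\ge c\lambda$. Let $x_0\in Q_d$. For a fixed small $r>0$ we have $L|x-x_0|^2\ge\T$ in $x_0+Q_r$. If $C_1$ is large, then $b+C_1|x-x_0|^2$ has no local maximum in this square. Indeed, at such a point $\beta+C_1|x-x_0|^2$ would also have a local maximum, contrary to Lemma \ref{L21}. So for every $s\in(0,r)$, the boundary of $x_0+Q_s$ contains a point where $b>J:=b(x_0)-C$. It follows that one of the two projections of $E_J$ has length at least $r/2$. By Lemma \ref{L24}(i), $J\le C$.
\end{proof}

\section{Approximation and partial regularity}\label{S3}

We keep the setting of Section \ref{S2} for the next two lemmas, and write $B_\rho(x)$ for balls. The first lemma is an estimate of Pogorelov type. Control of the gradient at two scales takes the place of a comparison function.

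\begin{Lemma}\label{L31}
There is a constant $K_0$ with the following property. Let $K\ge K_0$, $r_1=K^{-2n}$, $r_2=K^{-4n}$ and $x_0\in Q_d$. Suppose that
\begin{equation}\label{two}
|Du-Du(x_0)|\le K\rho\quad\text{in }B_\rho(x_0),\quad\text{for }\rho=r_1\text{ and }\rho=r_2.
\end{equation}
Then $\lambda\le Cr_2^{-2}$ in $B_{r_2}(x_0)$.
\end{Lemma}

\begin{proof}
Translate $x_0$ to $0$. Put $A_0=A(0,u(0),Du(0))$, $q=Du-Du(0)$ and
\[
v=u-u(0)-Du(0)\cdot x-\tfrac12A_0x\cdot x,\qquad h=2Kr_2^2 .
\]
By \eqref{two}, the quantities $|A-A_0|$, $|q|$ and $|Dv|$ are at most $\delta:=CKr_1$ in $B_{r_1}$. For large $K$ we also have $|v|\le h$ in $B_{r_2}$.

The function $\tilde v=v+\frac\delta2|x|^2$ satisfies $D^2\tilde v\ge w$ in $B_{r_1}$. It is therefore convex and non-negative, with $\det D^2\tilde v\ge c$. By the standard volume bound for sections of such functions (see \cite[Section 2]{M1}), the convex set $B_{r_1}\cap\{\tilde v<8h\}$ has volume at most $Ch^{n/2}$. Since this set contains $B_{r_2}$, it lies in $B_{r_3/2}$, where $r_3=CK^{n/2}r_2<r_1$. Thus $\tilde v\ge8h$ on $\partial B_{r_3}$.

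Let $\mu=C_1\delta$ with $C_1\ge1$, and define
\[
\eta=4h-v+\tfrac\mu2|x|^2 .
\]
For large $K$ we have $\mu r_3^2\le h$. Hence $\eta<0$ on $\partial B_{r_3}$, $\eta\le5h$ in $B_{r_3}$, and $\eta\ge3h$ in $B_{r_2}$. Moreover $|D\eta|\le2\delta$ in $B_{r_3}$, so that for a large fixed $C_1$,
\[
L\eta\ge-n+(\mu-C\delta)\T\ge-n+\tfrac\mu2\T .
\]
The differentiated equation gives $Lu_k=O(\T)$, and therefore $L(\frac12|q|^2)\ge\lambda-C\T$.

Set $\sigma=2/c_n$ and consider the maximum of
\[
\Phi=b+\tfrac\alpha2|q|^2+\sigma\log\eta
\]
over $B_{r_3}\cap\{\eta>0\}$. At a maximum point we may replace $b$ by the function $\beta$ of Lemma \ref{L21}. Then $D\beta=-\alpha D^2u\,q-\sigma D\eta/\eta$, whence
\[
c_n|D\beta|_w^2\ge\sigma\frac{|D\eta|_w^2}{\eta^2}-C\alpha^2\delta^2(\lambda+\T).
\]
The first term on the right cancels the gradient term in $\sigma L\log\eta$. We arrive at
\[
0\ge(\alpha-C-C\alpha^2\delta^2)\lambda+\Big(\frac{\sigma\mu}{2\eta}-C-C\alpha-C\alpha^2\delta^2\Big)\T-\frac{\sigma n}\eta .
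\]
Fix $\alpha=C+2$. As $K\to\infty$, we have $\delta\to0$ and $\mu/\eta\ge\delta/(5h)\to\infty$. Hence for large $K$, $\lambda\eta\le\sigma n$ at the maximum point. It follows that $\lambda\eta^\sigma\le Ch^{\sigma-1}$ wherever $\eta>0$ in $B_{r_3}$, and so $\lambda\le C/h$ in $B_{r_2}$.
\end{proof}

\begin{Lemma}\label{L32}
Let $J\ge C$ and $K=e^{3J}$. The points $x_0\in Q_d$ at which \eqref{two} fails can be covered by finitely many closed balls whose radii $\rho_i$ satisfy
\begin{equation}\label{cover}
e^{-12nJ}\le\rho_i\le Ce^{-J/n},\qquad\sum_i\rho_i^{n-1}\le C\tau(J).
\end{equation}
\end{Lemma}

\begin{proof}
Take $E=E_t$ from Lemma \ref{L24}(iii). Then $\lambda\le e^{2J}$ in $Q_{3d}\setminus E$, and $|E|\le Ce^{-J}$ by \eqref{mass}. We first apply Gustin's boxing argument \cite{Gu}. Since $E$ is open, each point of $E\cap Q_{2d}$ is the centre of a ball, of radius $s\le Ce^{-J/n}$, in which $E$ has density exactly $1/2$. By the relative isoperimetric inequality, the perimeter of $E$ in this ball is at least $cs^{n-1}$. Vitali's lemma then yields a cover of $E\cap Q_{2d}$ by balls $U_i$ with radii $s_i\le Ce^{-J/n}$ and $\sum s_i^{n-1}\le C\tau(J)$.

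Let $\rho$ be $r_1$ or $r_2$. For a small constant $\epsilon_0=\epsilon_0(n)$, call $x_0\in Q_d$ \emph{bad} if
\[
\sum\{s_i^{n-1}:\ U_i\cap B_{4n\rho}(x_0)\ne\emptyset\}\ge\epsilon_0\rho^{n-1}.
\]
The set of $y\in B_\rho(x_0)$ for which some coordinate line through $y$ meets $U_i$ has measure at most $C(n)\rho s_i^{n-1}$. So if $x_0$ is not bad, there is a point $y\in B_\rho(x_0)$ for which all the segments $\{y+te_k:|t|\le3\sqrt n\rho\}$ avoid $E$.

On these segments, the convex function $\bar u=u+C|x|^2$ exceeds its tangent plane at $y$ by at most $Ce^{2J}\rho^2$. The same bound holds on their convex hull, which contains $B_{3\rho}(y)$. By convexity, $|D\bar u-D\bar u(y)|\le Ce^{2J}\rho$ in $B_{2\rho}(y)$. For large $J$ this gives the inequality in \eqref{two} at the scale $\rho$.

It remains to cover the bad points. If $B_{4n\rho}(x_0)$ meets a ball $U_i$ with $s_i\ge\rho$, then $x_0$ lies in the concentric ball of radius $(4n+1)s_i$. Among the other bad points choose a maximal $\rho$-separated set. A ball $U_i$ with $s_i<\rho$ occurs in the above sum for at most $C(n)$ of the chosen points. Their number is therefore at most $C\tau(J)\rho^{1-n}$, and we take the balls of radius $\rho$ about them. The families for the two values of $\rho$ together satisfy \eqref{cover}.
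\end{proof}

To apply these estimates to viscosity solutions we solve a Robin problem in a small ball $D$, with inner normal $\nu$. We use the following special case of \cite[Lemma 3.2 and Theorem 4.1]{JTX}. Suppose that $A$ is strictly regular and bounded below, and that
\begin{equation}\label{Aconv}
(D_i\nu_j-A_{ij,k}\nu_k)\xi_i\xi_j\le-1
\end{equation}
on $\partial D$ for all $z,p$ and all unit tangent vectors $\xi$. Then a smooth elliptic solution $v$ of \eqref{eq} with $\epsilon D_\nu v=v-\varphi$ on $\partial D$ is bounded in $C^2(\overline D)$ in terms of $\sup|v|$, $\epsilon$ and the smooth data. The equation is then uniformly elliptic, and \cite{LieT} gives a bound in $C^{2,\alpha}(\overline D)$.

\begin{Lemma}\label{L33}
Let $A$ be regular and let $u$ be a viscosity solution of \eqref{eq}, with $|u|,|Du|\le M_0-1$ near $x_0$. Then in a ball about $x_0$, $u$ is the uniform limit as $\epsilon\to0$ of smooth elliptic solutions $u_\epsilon$ of \eqref{eq} with $A$ replaced by $A+\epsilon\sqrt{1+|p|^2}\,I$. They satisfy $|u_\epsilon|,|Du_\epsilon|\le M_0$.
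\end{Lemma}

\begin{proof}
Let $x_0=0$. We first modify the data for large $z$ and $p$. Choose the following smooth functions:
\begin{itemize}
\item a bounded function $\zeta(z)$ with bounded derivative, equal to $z$ for $|z|\le M_0$;
\item a compactly supported function $0\le\chi(p)\le1$, equal to $1$ for $|p|\le M_0+1$;
\item a convex function $\theta(p)\ge0$ with bounded gradient, vanishing for $|p|\le M_0$ and with $D^2\theta>0$ for $|p|>M_0$.
\end{itemize}
For large $N$ and $0<\epsilon<1/4$, put
\[
\hat A=\chi A(x,\zeta,p)+N\theta I,\quad \hat B=\chi B(x,\zeta,p)+1-\chi,\quad A^\epsilon=\hat A+\epsilon\sqrt{1+|p|^2}\,I .
\]
Near $0$, the matrix $\hat A$ is regular, $A^\epsilon$ is strictly regular, and $u$ solves the equation with data $\hat A,\hat B$. Uniformly in $\epsilon$ we have $-CI\le A^\epsilon\le C(1+|p|)I$ and $c\le\hat B\le C$, and the first derivatives of $A^\epsilon$ and $\hat B$ in $(z,p)$ are bounded.

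Fix a large constant $\Lambda$ and let $g=1-\frac\Lambda2|x|^2$. Then choose the ball $D$ about $0$, independently of $\epsilon$, so small that $g\ge\frac12$ and $|Dg|\le1$ in $D$, and \eqref{Aconv} holds for $A^\epsilon$. Take $\varphi_\epsilon$ smooth with $|\varphi_\epsilon-u|\le\epsilon$, and consider the problem
\begin{equation}\label{robin}
\det[D^2v-A^\epsilon(\cdot,v,Dv)]=\hat B(\cdot,v,Dv)\ \text{ in }D,\qquad\epsilon D_\nu v=v-\varphi_\epsilon\ \text{ on }\partial D.
\end{equation}

\emph{Existence.} As $D$ is small, $v_0=\frac a2|x|^2$ satisfies $D^2v_0-A^\epsilon(\cdot,z,Dv_0)\ge\frac a4I$ for all $z$ and all large $a$. Fix such an $a$. We interpolate linearly between $(\hat B,\varphi_\epsilon)$ and the functions of $x$ for which $v_0$ solves \eqref{robin}, and use the method of continuity \cite[Chapter 17]{GT}.

Let $v$ be an elliptic solution of an intermediate problem. For large $a'$, the function $v-\frac{a'}2|x|^2$ has no interior minimum, and $v+\frac{a'}2|x|^2$ has no interior maximum. The boundary condition therefore bounds $\sup|v|$, and the estimates quoted above give closedness. The linearisation of $\log\det w-\tilde B$, applied to $g$, is at most $(-\Lambda+C)\T<0$. Also $\epsilon D_\nu g-g<0$. Hence the linearised problem obeys the maximum principle and is uniquely solvable, which gives openness. We obtain a smooth elliptic solution $u_\epsilon$ of \eqref{robin}.

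\emph{Convergence.} Let $m=\max_{\overline D}|u-u_\epsilon|/g$, and suppose that $m>0$. One of the functions $\psi=u_\epsilon\pm mg$ touches $u$, from above or below respectively, at a point $x\in\overline D$.

If $x\in\partial D$, the Lipschitz bound for $u$ gives $\mp D_\nu u_\epsilon\le M_0+m$ at $x$. The boundary condition gives $\mp\epsilon D_\nu u_\epsilon\ge\frac m2-\epsilon$. Thus $m\le C\epsilon$.

If $x\in D$, then $|D\psi(x)|\le M_0$. Writing $w_\epsilon=D^2u_\epsilon-A^\epsilon(\cdot,u_\epsilon,Du_\epsilon)$, we have at $x$
\[
\pm\big(w_\epsilon-[D^2\psi-\hat A(\cdot,\psi,D\psi)]\big)\ge\big((\Lambda-C)m-C\epsilon\big)I .
\]
If the right hand side is not positive, then $m\le C\epsilon$. Otherwise, the definition of a viscosity solution, the superadditivity of $\det^{1/n}$ and the Lipschitz continuity of $\hat B^{1/n}$ give $(\Lambda-C)m-C\epsilon\le Cm$. Since $\Lambda$ is large, $m\le C\epsilon$ again.

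Thus $u_\epsilon\to u$ uniformly. Since $D^2u_\epsilon\ge-CI$, every limit of gradients $Du_\epsilon(x_\epsilon)$, with $x_\epsilon$ in a compact subset of $D$, is a subgradient of $u$. So on a smaller ball $|u_\epsilon|,|Du_\epsilon|\le M_0$ for small $\epsilon$, and there the modification of the data has no effect.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}(i)]
The statements are local, so we may assume that Lemma \ref{L33} applies on $Q_{4d}$. The approximating matrices are regular and uniformly bounded in $C^2$, and their constants $\omega_\epsilon$ converge to $\omega$. Wherever $D^2u_\epsilon$ is locally uniformly bounded, the Evans--Krylov and Schauder estimates \cite{GT} show that $u_\epsilon\to u$ smoothly. Theorem \ref{T3}(i) therefore follows from Lemma \ref{L25}.

In general, for each large integer $J$, Lemma \ref{L32} associates to $u_\epsilon$ a family of balls. By \eqref{cover}, their number is bounded and their radii are bounded below, independently of $\epsilon$. Along a diagonal sequence $\epsilon\to0$, these families converge, for every $J$, to a finite family of closed balls satisfying \eqref{cover}. Denote its union by $F_J$. By Lemma \ref{L31}, the sequence $u_\epsilon$ converges smoothly near each point of $Q_d\setminus F_J$. Hence
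\[
\Sigma\cap Q_d\subset F:=Q_d\cap\bigcap_JF_J .
\]
Since $\log(1/\rho_i)\le12nJ$, we get $\Hm_\kappa(F)\le C\liminf_{J\to\infty}J^\kappa\tau(J)$. This is at most $C$ for $\kappa=1$, and also for $\kappa=2$ if $\omega=0$.

In particular, $F$ has zero $(n-1)$-dimensional measure. The function $u$ is Lipschitz and semiconvex, so the measure $|D^2u|$ gives mass at most $Cs^{n-1}$ to small balls of radius $s$. It therefore does not charge $F$, and $u\in W^{2,1}_{\rm loc}$. Finally, $D^2u_\epsilon\to D^2u$ almost everywhere in $Q_d$. The integral estimates follow from Lemma \ref{L24}(ii), \eqref{mass} and Fatou's lemma.
\end{proof}

\section{Singular solutions}\label{S4}

The proof of Theorem \ref{T2} follows the scheme of Mooney \cite{M1,M2}, in which translates of a singular subsolution are placed along a Cantor set. The subsolution is designed to exploit the term $x_1u_1$ in
\[
Mu=D^2u+x_1u_1\,e_3\otimes e_3 .
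\]
For this operator $R_{313}=-p_1$.

\begin{proof}[Proof of Theorem \ref{T2}]
Write $x=(s,y,t,x')$ with $x'\in\R^{n-3}$. Fix $\epsilon\in(0,1)$ with $1+5\epsilon<\gamma$, and put $a=1+3\epsilon$ and $a'=1+4\epsilon$. Since $M$ is linear in $u$, it suffices to work with any constant $B=c_0>0$.

\emph{The subsolution.} Near the origin define
\[
X(y)=y^2\Big(\log\frac1{|y|}\Big)^a,\quad N=\sqrt{s^2+X^2},\quad\rho=N+X,\quad r=\frac\rho{\cos t},\quad\ell=\log\frac1r .
\]
With $f(r)=r\ell^{-\epsilon}$, set
\[
U=f(r)\cos t+\tfrac12|x'|^2 .
\]
In a small cube, $\ell\ge1$, $N$ is convex, $X''\ge(\log\frac1{|y|})^a$, and
\begin{equation}\label{Ub}
|s|\Big(\log\frac1{|s|}\Big)^{-\epsilon}\le U-\tfrac12|x'|^2\le|s|+2X(y).
\end{equation}
We also have $f'\ge\ell^{-\epsilon}$, $rf'-f=\epsilon r\ell^{-1-\epsilon}$ and $rf''\ge\epsilon\ell^{-1-\epsilon}$.

For $y\ne0$, the block of $MU$ in the variables $(s,y,t)$ is $P+m\,e_3\otimes e_3$, where
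\[
P=f'D^2\rho+\frac{f''}{\cos t}(D\rho-rD\cos t)\otimes(D\rho-rD\cos t)\ge0,
\]
\[
m=(rf'-f)\cos t+f'\frac{s^2}N .
\]
Its determinant is at least $m\det P'$, where $P'$ is the $(s,y)$ block of $P$. Because $D^2\rho=X''e_2\otimes e_2+D^2N$, we have $\det P'\ge f'X''P_{11}$. With $\sigma=s^2/N^2\in[0,1]$,
\[
m\ge\epsilon N\ell^{-\epsilon}\Big(\frac1\ell+\sigma\Big),\qquad
P_{11}=\frac{f'X^2}{N^3}+\frac{f''\sigma}{\cos t}\ge\frac{\epsilon\,\ell^{-\epsilon}}{2N}\Big(1-\sigma+\frac\sigma\ell\Big).
\]
The product of the two brackets is at least $(1-\sigma+\sigma^2)/\ell\ge3/(4\ell)$. Since $\ell\le2\log\frac1{|y|}$, we conclude that
\[
\det MU\ge\tfrac38\epsilon^2X''\ell^{-1-3\epsilon}\ge c_0>0 .
\]
No $C^2$ function touches $U$ from above on $\{y=0\}$. For $s\ne0$ this is because $\rho\ge|s|+X(y)$ and $X(y)/y^2\to\infty$. For $s=0$ it follows from \eqref{Ub}. Thus $U$ is a subsolution.

\emph{The Cantor set.} Let $r_k=2^{-k}k^{-a'}$, fix $k_0$ large, and set $I=[-r_{k_0}/2,r_{k_0}/2]$. Starting from $I$, replace each interval of length $r_k$ by its two end subintervals of length $r_{k+1}$. Let $S$ be the resulting Cantor set, and let $I_k$ be its $r_k$-neighbourhood. Then $|I_k|$ is comparable to $k^{-a'}$. The natural probability measure on $S$ gives mass at most $Cr(\log\frac1r)^{a'}$ to small intervals of length $r$. By the mass distribution principle,
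\begin{equation}\label{pos}
\Hm_{a'}(\{0\}\times S\times I^{n-2})>0 .
\end{equation}
Define a convex function $v\in C^1(\R)$ by
\[
v''=C_0\Big(1+\sum_{k\ge k_0}k^{a-1}\mathbf 1_{I_k}\Big).
\]
The sum is integrable because $a'>a$. Within distance $r_k$ of $S$ we have $v''\ge cC_0k^a$. Hence, for large $C_0$, the tangent line $l_{y_0}$ of $v$ at any $y_0\in S$ satisfies
\begin{equation}\label{sep}
v(y)-l_{y_0}(y)\ge2X(y-y_0)\qquad\text{for }|y|\le r_{k_0}.
\end{equation}

\emph{The solution.} In $\Omega=Q_{r_{k_0}}$ put
\[
\phi=|s|+v(y)+\tfrac12|x'|^2,\qquad U_{y_0}=U(s,y-y_0,t,x')+l_{y_0}(y)\quad(y_0\in S).
\]
Each $U_{y_0}$ is a subsolution. By \eqref{Ub} and \eqref{sep}, $U_{y_0}\le\phi$, with equality on $\{s=0,\ y=y_0\}$. If $\psi$ touches $\phi$ from below, then at the contact point $(M\psi)_{11}\le0$ when $s\ne0$, and $(M\psi)_{33}\le0$ when $s=0$. So $\phi$ is a supersolution.

Let $u$ be the supremum of all subsolutions lying between one fixed $U_{y_0}$ and $\phi$. These subsolutions are convex in the variables other than $t$. They are therefore uniformly locally Lipschitz in those variables. Consequently they are uniformly locally semiconvex in $t$, and so uniformly locally Lipschitz in all variables. By Perron's argument \cite[Section 4]{CIL}, $u$ is a viscosity solution. The maximum of two subsolutions is a subsolution, so $U_{y_0}\le u\le\phi$ for every $y_0\in S$.

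By \eqref{Ub}, $u$ is not twice differentiable at any point of $\{0\}\times S\times I^{n-2}$. Since $\gamma>a'$, the first assertion follows from \eqref{pos}, with $\Omega'=Q_{3r_{k_0}/4}$.

For the second assertion, let $k$ be large, $y\in I_k$ and $(t,x')\in I^{n-2}$. Choose $y_0\in S$ within distance $r_k$ of $y$. We use $u\ge U_{y_0}$ at $s=\pm\sqrt{r_k}$, and $u\le\phi$ at $s=0$, where $v(y)-l_{y_0}(y)\le Cr_k$. Since $u$ is convex in $s$ and belongs to $W^{2,1}_{\rm loc}$, for almost every such $(y,t,x')$ we obtain
\[
\int_{-\sqrt{r_k}}^{\sqrt{r_k}}u_{ss}\,ds\ge ck^{-\epsilon}-C\sqrt{r_k}.
\]
The set where $u_{ss}\le r_k^{-1/4}$ contributes at most $2r_k^{1/4}$ to this integral. Integration over $I_k\times I^{n-2}$ gives
\[
\int_{\Omega'\cap\{|D^2u|>r_k^{-1/4}\}}|D^2u|\ge ck^{-a'-\epsilon}.
\]
As $\log(1/r_k)$ is comparable to $k$ and $a'+\epsilon<\gamma$, the proof is complete.
\end{proof}

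\begin{proof}[Proof of Theorem \ref{T3}(ii)]
After a rotation, $A_{22,11}<0$ at some point $(x^0,z^0,p^0)$. We construct the partial Legendre transform $U(s,t)$ of the solution, so that
\[
x=(U_s,t),\qquad u=sU_s-U,\qquad Du=(s,-U_t).
\]
Where $U_{ss}>0$, a direct computation gives, with $\xi=(U_{st},1)$,
\begin{equation}\label{leg}
\det Mu=\frac{E}{U_{ss}}+A_{11}U_{tt}+\det A,\qquad E=-U_{tt}-A_{ij}\xi_i\xi_j .
\end{equation}
Put $\sigma=s-p_1^0$ and take
\[
U=g_0(t)+g_1(t)\sigma+\epsilon\sigma^4 .
\]
Then $\xi=(g_1',1)$. The vector $Du$ is affine in $\sigma$ with slope $\eta=(1,-g_1')\perp\xi$, while $x$ and $u$ differ from their values at $\sigma=0$ by $O(\sigma^3)$. Let $g_0,g_1$ solve the ordinary differential system
\[
g_0''=-A_{ij}\xi_i\xi_j,\qquad g_1''=-A_{ij,k}\xi_i\xi_j\eta_k,
\]
with $A$ evaluated on $\sigma=0$. We choose the initial values at $t=x_2^0$ so that $g_1'=0$ and $(x,u,Du)=(x^0,z^0,p^0)$ there.

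It follows that $E=\sigma^2e(s,t)$, where $e$ is smooth and equals $-\frac12A_{22,11}>0$ at the base point. Since $U_{ss}=12\epsilon\sigma^2$, the right hand side of \eqref{leg} extends to a smooth function $B_0(s,t)$. For small $\epsilon$ it is positive near the base point. Choose a smooth $B>0$ that equals $B_0(p_1,x_2)$ near $(x^0,z^0,p^0)$.

The resulting function $u$ is $C^1$ near $x^0$. Off the curve $\Gamma=\{x_1=g_1(x_2)\}$ it is a smooth solution, which is elliptic because $(Mu)_{11}=1/U_{ss}-A_{11}>0$. We have
\[
u_1-p_1^0=\Big(\frac{x_1-g_1(x_2)}{4\epsilon}\Big)^{1/3},
\]
so $u$ is singular on $\Gamma$ and cannot be touched there from above by a $C^2$ function. If $\psi$ touches $u$ from below at a point of $\Gamma$, differentiating twice along $\Gamma$ gives $\psi_{ij}\xi_i\xi_j\le-g_0''=A_{ij}\xi_i\xi_j$. Thus $M\psi$ is not positive definite at that point. Hence $u$ is a viscosity solution with $\Sigma=\Gamma$.
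\end{proof}

Adding $\frac12(x_3^2+\dots+x_n^2)$ to such a solution, and extending $A$ by zero, produces a singular hypersurface in $\R^n$. So condition \eqref{reg} cannot be omitted from Theorem \ref{T1} in any dimension.

\end{document}
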